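\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cla}{\mathcal{A}}
\newcommand{\cld}{\mathcal{D}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\cln}{\mathcal{N}}
\newcommand{\clp}{\mathcal{P}}
\newcommand{\clq}{\mathcal{Q}}
\newcommand{\cls}{\mathcal{S}}
\newcommand{\clt}{\mathcal{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Maximal submodules in polydiscs}
\author{Claude}
\date{Autonomous unpublished manuscript}

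\begin{abstract}
Every maximal shift-invariant subspace of the Hardy space or the Bergman space of the disc has codimension one. We prove that this fails in polydiscs. The Hardy space over $\D^n$, $n\geq 5$, and the Bergman space over $\D^n$, $n\geq 3$, have maximal submodules of infinite codimension. Equivalently, there are infinite dimensional Jordan blocks in finitely many variables with no nontrivial joint invariant subspace.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec: intro}

A basic principle of commutative algebra says that maximal ideals come from points. In a Hilbert space of analytic functions, closed shift-invariant subspaces take the place of ideals, and one would like to know whether the principle survives. In the Hardy and Bergman spaces of the unit disc $\D$ it does. The purpose of this paper is to show that it does not in polydiscs.

Let $H^2(\D^n)$ and $L^2_a(\D^n)$ denote the Hardy and Bergman spaces over $\D^n$. A closed subspace $\cls$ of either space is a \textit{submodule} if $z_i\cls\subseteq\cls$ for all $i$. A proper submodule is \textit{maximal} if no other proper submodule contains it. The space $\clq=\cls^\perp$ is a \textit{quotient module}, and the tuple of \textit{model operators}
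\[
(P_\clq M_{z_1}|_\clq,\ldots,P_\clq M_{z_n}|_\clq)
\]
is also called an $n$-variable \textit{Jordan block}. Thus $\cls$ is maximal exactly when its Jordan block has no nontrivial joint invariant subspace. Commuting matrices have a common eigenvector, so a maximal submodule of finite codimension consists of the functions vanishing at one point of $\D^n$.

\begin{question}\label{quest}
Does every maximal submodule of $H^2(\D^n)$, or of $L^2_a(\D^n)$, have codimension one?
\end{question}

For $H^2(\D)$ the answer is yes, by Beurling's theorem. For $L^2_a(\D)$ it is yes by a theorem of Hedenmalm \cite{Hed}. Extensions in one variable are due to Atzmon \cite{Atz}, Trent \cite{Tre}, and Guo, He and Hou \cite{GHH}. For $H^2(\D^2)$ this is the joint invariant subspace problem for Jordan blocks discussed by Yang \cite[Section 5]{Yang}, where affirmative answers are recorded in special cases, such as that of doubly commuting model operators. We know of no earlier answer for any finite $n\geq 2$. Our main result is the following.

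\begin{thm}\label{thm: main}
The spaces $H^2(\D^n)$, $n\geq 5$, and $L^2_a(\D^n)$, $n\geq 3$, have maximal submodules of infinite codimension.
\end{thm}

The theorem leaves open $H^2(\D^n)$ for $2\leq n\leq 4$, including the case considered by Yang, and $L^2_a(\D^2)$. It is deduced from a result on the bidisc.

\begin{thm}\label{thm: bidisc}
There exist an infinite dimensional quotient module of $L^2_a(\D^2)$ and a bounded operator on it which commutes with both model operators and has no nontrivial closed invariant subspace.
\end{thm}

Hilbert space operators without hyperinvariant subspaces \cite{OAI} (see also \cite{MT}) and without invariant subspaces \cite{Cl} (see also \cite{Bad, Tao}) were found only recently. These examples do not answer Question \ref{quest}. The operator of \cite{Cl} is a norm limit of infinite amplifications of matrices, and the $C^*$-algebra generated by such a tower contains no nonzero compact operator \cite[Theorem A]{Bad}. The $C^*$-algebra of a Jordan block always contains an operator of rank one, namely its defect operator.

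We use no theorem from these papers, but we borrow two ideas from the coupled-block construction of \cite{Cl}, as presented in \cite{Bad}. The first is to embed a finite dimensional space diagonally in several copies of itself, on which polynomials act independently, and to average over the copies. The second is to join the copies in a Jordan chain, so that a vector which is nonzero in one copy generates the later ones. Both appear in the first step of the proof of Proposition \ref{prop: mixing}.

The main new task is to place such copies inside a fixed space of scalar functions, where every joint eigenspace has dimension one. We move the eigenvalues close to the boundary and replace each copy by a dilation carried by monomials of high degree. The dilation brings in unwanted vectors. To remove them, we realize it inside sums of local modules, in which a vector with nonzero residue is cyclic. These modules are built from the curves $z^N+w^N=\gamma z$. The use of curves of high degree which imitate a point not lying on them goes back to Cole's counterexample to the corona problem (see \cite[Chapter 4]{Gam}).

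The paper is organized as follows. Section \ref{sec: basics} fixes notation and reduces Theorem \ref{thm: main} to Theorem \ref{thm: bidisc}. Section \ref{sec: local} constructs the local modules. In Section \ref{sec: cover} they are used to cover an abstract finite dimensional module by a quotient module. Section \ref{sec: mixing} produces the next abstract module from a given cover. Section \ref{sec: limit} alternates the two constructions and passes to the limit. Section \ref{sec: remarks} contains some remarks.

\section{Basic settings}\label{sec: basics}

Let $\cld$ be the Hilbert space of sequences $(u_i)_{i\geq0}$ with $\|u\|^2=\sum(i+1)|u_i|^2<\infty$. Write $k_c=(c^i)_{i\geq 0}$ for $c\in\D$, and let $d_n$ be the unit vector with a single, positive, entry at index $n$. We work in $\clh=\cld\otimes\cld$, with the backward shifts
\[
(Xy)(i,j)=y(i+1,j),\qquad (Wy)(i,j)=y(i,j+1).
\]
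The pair $(X,W)$ is unitarily equivalent to $(M_z^*,M_w^*)$ on $L^2_a(\D^2)$. So quotient modules correspond to the closed subspaces invariant under $X$ and $W$, which we simply call \textit{invariant}. After taking adjoints, Theorem \ref{thm: bidisc} asks for an infinite dimensional invariant $E\subseteq\clh$ and an operator $A$ on $E$ which commutes with $X$ and $W$ and has no nontrivial closed invariant subspace.

\begin{proof}[Proof of Theorem \ref{thm: main} from Theorem \ref{thm: bidisc}]
We may assume $\|A\|\leq 1/2$. In the manner of the standard model \cite{MV}, define $U:E\to\ell^2(\mathbb{Z}_+^5)$ by
\[
(Uy)(i_1,i_2,j_1,j_2,l)=(A^ly)(i_1+i_2,j_1+j_2).
\]
Then $\|Uy\|^2=\sum_l\|A^ly\|^2$, so $U$ is bounded and bounded below. It intertwines $(X,X,W,W,A)$ with the five backward shifts. Hence $UE$ is an infinite dimensional quotient module of $H^2(\D^5)$ containing no other nonzero quotient module, and $(UE)^\perp$ is maximal. For $L^2_a(\D^3)$, use the map $y\mapsto((A^ly)(i,j))_{i,j,l}$ into $\cld^{\otimes3}$. For larger $n$, regard the functions as constant in the additional variables.
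\end{proof}

For $q\in H^\infty(\D^2)$ we write $qy=q(X,W)y$. Then
\begin{equation}\label{eq: pairing}
\|qy\|\leq\|q\|_\infty\|y\|,\qquad |(qy)(0,0)|\leq\|q\|_{L^2_a}\|y\|.
\end{equation}
A function norm without a subscript is the $H^2$ norm. Let $[v]$ be the invariant subspace generated by $v$, and call $v$ \textit{finite} if $\dim[v]<\infty$. The joint eigenvectors are the multiples of $k_x\otimes k_\beta$, so the entries of a finite vector decay exponentially. For finite $v$, the formula $\Gamma_vq=qv$ defines a bounded operator $\Gamma_v:H^2(\D^2)\to\clh$. We use the same notation in one variable, where
\begin{equation}\label{eq: dn}
\|qd_n\|^2=\sum_j\Big(1-\frac{j}{n+1}\Big)_+|q_j|^2,\qquad\text{and}\qquad \Gamma_{d_n}^*\to0\ \text{ strongly as } n\to\infty.
\end{equation}
Put $b_p(z)=(z-p)/(1-\bar pz)$. By the M\"obius invariance of the Bergman space, $(b_p(X),b_\beta(W))$ is unitarily equivalent to $(X,W)$.

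Let $K$ be a finite dimensional Hilbert space. We write $r(S)$ for the spectral radius of an operator $S$ on $K$. If $r(S)<1$ and $Y=\sum\zeta^jY_j\in H^2_K(\D)$, we put $Y(S)=\sum S^jY_j$. A \textit{weight} on $K$ is a trigonometric polynomial $\omega$ with positive semidefinite values. It is \textit{strict} if the values are invertible. We set
\[
\|Y\|_\omega^2=\int_\T\langle\omega Y,Y\rangle\,dm,
\]
and regard vectors of $K$ as constant functions. For an operator $p$ on $K$, let $\|p\|_\omega$ be the least $C$ such that $p^*\omega p\leq C^2\omega$ on $\T$.

\begin{defn}
A \textit{diagonal system} is a finite dimensional space $K$ with commuting operators $A,X,W$ such that $A$ has simple spectrum. We write $\cla(K)$ for the algebra of polynomials in $A$. An operator $p\in\cla(K)$ is \textit{subordinate} to $k\in K$ if it annihilates each eigenvector of $A$ whose coefficient in $k$ is zero.
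\end{defn}

We shall quote three classical results.
\begin{itemize}
\item (Fej\'er--Riesz \cite{Ros}.) A strict weight factors as $\Theta^*\Theta$, where $\Theta$ is a matrix polynomial invertible on $\overline\D$.
\item (Motzkin--Taussky \cite{MoT}.) Every commuting pair of matrices is a limit of simultaneously diagonalizable pairs.
\item (Mergelyan.) Polynomials are dense in the continuous functions on a simple arc.
\end{itemize}
Parameters are always chosen in the order in which they are introduced. An error is called \textit{small} if it can be made as small as we please in comparison with everything fixed earlier.

\begin{lem}\label{lem: peak}
Let $\xi_1,\ldots,\xi_d\in\T$ be distinct.
\begin{enumerate}
\item For each $t>1$ there are polynomials $F_l$ with $F_l(0)=0$, $F_l(\xi_{l'})=\delta_{ll'}$ and $\sum|F_l|<t$ on $\overline\D$.
\item If $\alpha_0,\ldots,\alpha_d$ lie in a bounded domain $\Omega\subseteq\C$, there is a function $\phi$, holomorphic near $\overline\D$ and with values in $\Omega$, such that $\phi(0)=\alpha_0$ and $\phi(\xi_l)=\alpha_l$.
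\end{enumerate}
\end{lem}

\begin{proof}
The polynomials $\bar\xi_l\zeta((1+\bar\xi_l\zeta)/2)^n$ are bounded by $1$ and tend to zero uniformly away from $\xi_l$. Their matrix of values at the points $\xi_{l'}$ tends to the identity, and applying its inverse gives (1). For (2), compose a suitable $\sum c_lF_l$, $|c_l|<1$, with a covering map $\D\to\Omega$ that sends $0$ to $\alpha_0$.
\end{proof}

Let $\clt_M=\C[\zeta]/(\zeta^M)$, identified with the polynomials of degree less than $M$ in the $H^2$ norm. Take points $\zeta_l\in\D$ close to $\xi_l$, and put $\ell_l(q)=(1-|\zeta_l|^2)^{1/2}q(\zeta_l)$. For $c\in H^\infty(\D)$, the product $cq$ taken in $\clt_M$ satisfies
\begin{equation}\label{eq: ell}
\|cq\|\leq\|c\|_\infty\|q\|,\qquad|\ell_l(cq)-c(\zeta_l)\ell_l(q)|\leq|\zeta_l|^M\|c\|_\infty\|q\|.
\end{equation}
The normalized Szeg\"o kernels at the points $\zeta_l$ are almost orthonormal. Multiplying combinations of their truncations by $\zeta^k$, we obtain the following for fixed $k\geq0$ and large $M$.

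\begin{itemize}
\item[(I)] If $b\in\C^d$ is supported on $\{l:|\zeta_l|^k\geq1/2\}$, there is $q\in\zeta^k\clt_M$, depending linearly on $b$, with $\ell_l(q)=b_l$ for all $l$ and $\|q\|\leq3\|b\|$.
\end{itemize}

The last lemma of this section finds any finite number of almost orthogonal copies of the low degree part of $H^2(\D)$ inside $\cld$.

\begin{lem}\label{lem: channels}
Let $d,n'\geq1$ and $\delta>0$, and let $P$ be a finite rank projection on $\cld$. There are finitely supported $e_1,\ldots,e_d\in\cld$ and a finitely supported decreasing function $\theta:\mathbb{Z}_+\to[0,1]$ with $\theta(n')\geq1-\delta$ such that
\[
\Big|\,\big\|\sum_\mu F_\mu e_\mu\big\|^2-\|F\|_\theta^2\Big|\leq\delta\|F\|^2,\qquad\Big\|P\sum_\mu F_\mu e_\mu\Big\|\leq\delta\|F\|
\]
for all $F=(F_\mu)\in H^2_{\C^d}(\D)$, where $\|F\|_\theta^2=\sum_j\theta(j)\|\hat F(j)\|^2$.
\end{lem}

\begin{proof}
Let $\chi=e^{2\pi i/d}$ and $e_\mu=s^{-1/2}\sum_{t=1}^s\chi^{\mu t}d_{n_t}$, with $s$ large and $n_1<\cdots<n_s$ growing rapidly. By \eqref{eq: dn}, the operators $P\Gamma_{d_{n_t}}$ and $\Gamma_{d_{n_t}}^*\Gamma_{d_{n_{t'}}}$, $t\neq t'$, are small. So, up to a small error, $\Gamma_{e_\mu}^*\Gamma_{e_\nu}$ is diagonal with entries $s^{-1}\sum_t\chi^{(\nu-\mu)t}(1-j/(n_t+1))_+$. For $\mu=\nu$ this defines $\theta(j)$. For $\mu\neq\nu$ it is at most $2d/s$ in modulus, by summation by parts.
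\end{proof}

\section{Local modules}\label{sec: local}

In this section we approximate a finite vector by one whose spectrum is prescribed, while keeping control of the whole subspace that the approximant generates. We begin with a spectrum consisting of one point.

\begin{lem}\label{lem: local}
Let $(p,\beta)\in\D^2$, let $\psi\in\C[z]$ satisfy $\psi(p)=1$, let $v$ be a finite vector, and let $\ep,\delta>0$. For all large $N$ there are a finite vector $g_N$, a function $\Phi_N\in H^\infty(\D^2)$, and operators $\Lambda_N:\clh\to H^2(\D^2)$ and $D_N:\clh\to\clh$ with the following properties.
\begin{enumerate}
\item The only joint eigenvalue on $[g_N]$ is $(p,\beta)$, and $\|g_N-\psi v\|\leq4\ep$.
\item $\Phi_N\to b_p(z)$ in $L^2_a(\D^2)$.
\item $\|\Lambda_N\|\leq C/\ep$, where $C$ depends only on $(p,\beta)$, and $\|D_N-\Gamma_v\Lambda_N\|\leq\delta$. Both $\Lambda_N$ and $D_N$ tend strongly to zero.
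\item If $y=qg_N$, then $\Phi_N(y-D_N\psi y)=0$ and $(\Lambda_N\psi y)(p,\beta)=q(p,\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Composition with $(b_p,b_\beta)$ is bounded and invertible on $H^2(\D^2)$ and $L^2_a(\D^2)$. So we may assume $p=\beta=0$, with $\psi$ now holomorphic near $\overline\D$. Truncating $v$ changes $v$ and $\Gamma_v$ by as little as we please, so we may also assume that $v$ is supported in $[0,L)^2$. Put
\[
\gamma=N^{-2/5},\qquad s=w^N-\gamma z,\qquad F=s+z^N,\qquad\Phi_N=-F/\gamma.
\]
Then $\|\Phi_N-z\|_{L^2_a}=O(N^{-1/10})$, which is (2).

For $0\leq j<N$ and $k\geq0$ define
\[
v'(i,j+kN)=(1-k)\gamma^kv(i+k,j).
\]
Substitution gives $s^2v'=0$, and $v'$ is supported in the columns $i<L$. Hence $Fsv'=0$. The vector $v'-v$ has at most $L^3$ nonzero entries. They are $O(\gamma^2)$ and lie in $[0,L)\times[0,LN)$. Therefore $\|\Gamma_{v'-v}\|=O(\gamma^2\sqrt N)$.

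Let $h(i,j+kN)$ be the coefficient of $z^{2N-1}$ in $z^i(\gamma z-z^N)^k$ when $j=N-1$, and zero when $0\leq j<N-1$. Then $h$ is finitely supported, vanishes for $i\geq2N$, and satisfies $Fh=0$. Modulo $z^{2N}$ we have $(\gamma z-z^N)^k=\gamma^kz^k-k\gamma^{k-1}z^{N+k-1}$, so that $\|h\|^2\leq(6+o(1))N^2$. Thus
\[
g_N=\psi v'+\frac{\ep}{N}h
\]
satisfies (1).

Define
\begin{align*}
\Lambda_Ny&=\frac N\ep\sum_{a,b<L}y(2N-1-a,N-1-b)\,z^aw^b,\\
\Lambda_N'y&=\frac N\ep\sum_{a<L,\ b<N}\big[\gamma\,y(N-a,N-1-b)-y(N-1-a,2N-1-b)\big]z^aw^b,
\end{align*}
and $D_N=\Gamma_v\Lambda_N+\Gamma_{v'-v}\Lambda_N'$. The weights in the norm of $\clh$ give $\|\Lambda_N\|\leq1/\ep$ and $\|\Lambda_N'\|=O(\gamma\sqrt N)$. Hence $\|D_N-\Gamma_v\Lambda_N\|=O(\gamma^3N)=O(N^{-1/5})$. Both operators involve only the columns $i\geq N-L$. This proves (3).

Finally, let $y=qg_N$. All vectors in sight are finitely supported, so we may treat $\psi q$ as a polynomial. Write
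\[
\psi q=r_0+r_1s+r_2z^N,
\]
with $r_0$ of degree less than $N$ in each variable. In the columns $i\geq L$, the vector $\psi y$ agrees with
\[
u=\frac\ep N\psi qh=\frac\ep N\big(r_0+(r_2-r_1)z^N\big)h.
\]
Since $z^Nh$ vanishes for $i\geq N$, the coefficient of $z^aw^b$ in $r_0$ is $(N/\ep)u(2N-1-a,N-1-b)$. Since $Fu=0$, we also have $u(i+N,j)=\gamma u(i+1,j)-u(i,j+N)$. So $\Lambda_N\psi y$ and $\Lambda_N'\psi y$ are the parts of $r_0$ with $a,b<L$ and with $a<L$, respectively. It follows that $(\Lambda_N\psi y)(0,0)=q(0,0)$ and $D_N\psi y=r_0v'$. Consequently
\[
y-D_N\psi y=r_1sv'+\frac\ep Nqh,
\]
and this vector is annihilated by $F$.
\end{proof}

Next we place one such module at each point of a set $\Sigma\times\{\beta\}$, where $\Sigma=\{p:p^N=\gamma\}$. If $[g]$ has this joint spectrum and $y=qg$, we define the \textit{residue} $\res y$ to be the remainder of $q(\cdot,\beta)$ modulo $z^N-\gamma$. Suppose $|x|<1/4$ and $|x|^N<\gamma<1/2$. Splitting $f\in H^2(\D)$ into blocks of $N$ coefficients shows that its remainder $f^\sharp$ satisfies
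\begin{equation}\label{eq: remainder}
\|f^\sharp\|\leq2\|f\|,\qquad|f^\sharp(x)-f(x)|\leq4\gamma\|f\|.
\end{equation}

\begin{lem}\label{lem: circle}
Let $|x|,|\beta|<1/4$, let $V$ be a finite dimensional invariant subspace, and let $v\in V$ satisfy $Xv=xv$. Let $\ep,\delta>0$ and $n_0\geq1$. There are $N\geq2$ and $\gamma$ with $|x|^N<\gamma<\min(\delta,1/2)$, and a finite vector $g$, such that $[g]$ has joint spectrum $\Sigma\times\{\beta\}$ and the following hold with an absolute constant $C$.
\begin{enumerate}
\item $\|g-v\|\leq C\ep$.
\item For $y\in[g]$ and $u=y-P_Vy$, there is $Y\in H^2(\D)$ with
\[
\ep(\|Y\|+\|\res y\|)\leq C\|u\|,\qquad\|P_Vy-Y(w)v\|+|Y(\beta)-(\res y)(x)|\leq\delta\|u\|.
\]
\item Suppose that $y\in[g]$ and $\res y\neq0$, and that $Y'\in\C[w]$ has degree at most $n_0$ and $Y'(\beta)=0$. Then some polynomial $c$ vanishing on $\Sigma\times\{\beta\}$ satisfies
\[
\|cy-Y'v\|\leq C\ep\|Y'\|,\qquad\|P_V(cy-Y'v)\|\leq\delta\|Y'\|.
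\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\gamma$ small in terms of $\ep$, $\delta$ and $\|\Gamma_v\|$. Let $B_0=\operatorname{span}\{k_p:p\in\Sigma\}$ and $B=B_0\otimes\cld=\ker(X^N-\gamma)$. For $b\in B$ we have $|b(i,j)|=|b(i+N,j)|/\gamma\leq\|b\|/(\gamma\sqrt N)$. So we may fix $N$ with
\[
|x|^N<\gamma,\qquad\|P_VP_B\|\leq\gamma,\qquad\|P_{B_0}k_x\|\leq\tfrac12\|k_x\|.
\]
Write $\Sigma=\{p_1,\ldots,p_N\}$, and let $L_1,\ldots,L_N$ be the Lagrange polynomials. Fix a small $\ep'>0$. For a large integer $n$, to be chosen later, put
\[
\tilde v=v+\ep(d_n\otimes k_\beta+k_x\otimes d_n).
\]
Note that $\|\Gamma_{\tilde v}\|$ is bounded independently of $n$.

\smallskip
\noindent\textit{Claim.} There is a constant $C_1$, independent of $n$, with the following property. Given $\delta'>0$ and a finite rank operator $T$ vanishing on $B$, there are finite vectors $g_1,\ldots,g_N$ such that $[g_l]$ has joint spectrum $\{(p_l,\beta)\}$, $\|g_l-L_l^2\tilde v\|\leq4\ep'$, and to each $y=\sum q_lg_l$ corresponds a function $q\in H^2(\D^2)$ with
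\begin{equation}\label{eq: claim}
\|q\|\leq C_1\|y\|,\quad\|T(y-q\tilde v)\|\leq\delta'\|y\|,\quad\max_l|(q-q_l)(p_l,\beta)|\leq\delta'\|y\|.
\end{equation}

Let $B_k=\sum_{l>k}k_{p_l}\otimes\cld$ for $k\geq1$. We prove \eqref{eq: claim} by induction on $k$ for $y$ in the direct sum
\[
R_k=[g_1]+\cdots+[g_k]+B_k,\qquad R_0=B,
\]
with $q_l=0$ for $l>k$. For $k=0$ take $q=0$. Suppose it holds on $R_{k-1}$ with a much smaller $\delta'$. Apply Lemma \ref{lem: local} at $(p_k,\beta)$, with $\psi=L_k$, the vector $L_k\tilde v$, the number $\ep'$ and a small last parameter. Denote the index of that lemma by $m$. The operators $U_m=I-D_m\psi(X)$ tend strongly to $I$, and they are bounded by a constant independent of $n$, $T$ and $\delta'$.

It suffices to show that every sequence of unit vectors $y_m=s_m+y_m'+b_m$ has a subsequence satisfying \eqref{eq: claim}. Here $s_m\in\sum_{l<k}[g_l]$, the vector $y'_m$ lies in the $m$-th subspace given by Lemma \ref{lem: local}, and $b_m\in B_k$. As $\psi b_m=0$, the vector
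\[
U_m(y_m-s_m)=U_my_m'+b_m
\]
is annihilated by $\Phi_m\prod_{l>k}(z-p_l)$. By \eqref{eq: pairing} and Lemma \ref{lem: local}(2), any weak limit of such vectors is annihilated by $\prod_{l\geq k}(z-p_l)$. If $\|s_m\|\to\infty$ along a subsequence, division by $\|s_m\|$ would give a nonzero vector of $\sum_{l<k}[g_l]$ annihilated by this product, which is impossible. So, along a subsequence, $s_m\to s$ and $U_my_m$ converges weakly to some $y^*=s+b\in R_{k-1}$, with $b\in\sum_{l\geq k}k_{p_l}\otimes\cld$. Let $q^*$ correspond to $y^*$, and put $q=q^*+L_k\Lambda_m\psi y_m$. Then
\[
T(y_m-q\tilde v)=T(U_my_m-q^*\tilde v)+T(D_m-\Gamma_{L_k\tilde v}\Lambda_m)\psi y_m
\]
is small for large $m$. At $(p_l,\beta)$, $l\neq k$, the function $q$ agrees with $q^*$. At $(p_k,\beta)$, the required estimate follows from Lemma \ref{lem: local}(4), because $\Lambda_m\psi s_m\to0$. Lastly, $\|q\|$ is bounded independently of $n$, $T$ and $\delta'$. The claim is proved.
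\smallskip

By Hermite interpolation there are polynomials $r_l(z)$ with $\sum r_lL_l^2=1$, and then $r_l(p_l)=1$. Put $g=\sum r_lg_l$. Then $[g]=\sum[g_l]$, and $\res(\sum q_lg_l)$ takes the value $q_l(p_l,\beta)$ at $p_l$. Property (1) holds since $\ep'$ is small.

For (3), choose $l$ with $(\res y)(p_l)\neq0$. Then $g_l\in[y]$, so some multiple $c$ of $Y'$ satisfies $cy=Y'g_l/L_l(x)^2$. Since $Y'(\beta)=0$,
\[
Y'L_l^2\tilde v/L_l(x)^2=Y'v+\ep\,k_x\otimes Y'd_n.
\]
This gives (3), for $\ep'$ small and $n$ large.

It remains to choose $n$, $T$ and $\delta'$ so that (2) holds. Take $y$ and $q$ as in \eqref{eq: claim}. Let $f$ and $Y$ be the Taylor polynomials of degree $n_1$ of $q(\cdot,\beta)$ and $q(x,\cdot)$. Since $C_1$ does not depend on $n$, we can fix $n_1$ independently of $n$ so that, for small $\delta'$,
\begin{equation}\label{eq: trunc}
\|qv-Yv\|+|Y(\beta)-f(x)|+\|\res y-f^\sharp\|\leq\gamma\|y\|.
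\end{equation}
Let $J_n=\operatorname{span}\{d_{n-j}:0\leq j\leq n_1\}$. Let $P_0,P_1,P_2$ be the projections onto $V$, $J_n\otimes k_\beta$ and $k_x\otimes J_n$. Put $T_i=P_i(I-P_B)$ and $T=(T_0,T_1,T_2)$. As $n\to\infty$, \eqref{eq: dn} gives $\|T_1P_V\|+\|T_2P_V\|\to0$ and, up to errors $o(1)\|q\|$,
\[
T_0q\tilde v=T_0qv,\qquad\|T_1q\tilde v\|\geq\ep\|f\|,\qquad\|T_2q\tilde v\|\geq\tfrac12\ep\|Y\|.
\]
Hence, for $n$ large and $\delta'$ small,
\[
\ep(\|f\|+\|Y\|)\leq3\|u\|+\gamma\|y\|,\qquad\|P_Vy-Yv\|\leq\gamma\|y-Yv\|+2\gamma\|y\|.
\]
As $\gamma$ is small, these imply $\|y\|\leq C(1+\|\Gamma_v\|/\ep)\|u\|$. Substituting this back, and using \eqref{eq: remainder} and \eqref{eq: trunc}, we obtain (2).
\end{proof}

\section{Coverings}\label{sec: cover}

We now cover a diagonal system by an invariant subspace of $\clh$. For a finite dimensional $E=[g]$, let $\cla(E)$ be the algebra of polynomials in $X|_E$ and $W|_E$, and let $\fn$ be the ideal of its nilpotent elements. Part (4) below removes the unwanted vectors created by the covering. Part (5) allows the next step of the construction to tie $E$ to $K$.

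\begin{prop}\label{prop: cover}
Let $K$ be a diagonal system with a Hilbert norm $|\cdot|$ such that $|X|,|W|<1/4$. Let $\omega$ be a strict weight on $K$ with $\|X\|_\omega\leq1/2$. Let $J:K\to\clh$ intertwine $X$ and $W$, let $V\supseteq JK$ be a finite dimensional invariant subspace, and let $0<\tau\leq1/2$.

Then there are a finite dimensional subspace $E=[g]$ with $\dim E\geq2$, a unital homomorphism $p\mapsto\tilde p$ from $\cla(K)$ to $\cla(E)$, and linear maps $\sigma:K\to E$ and $\Pi:E\to K$, with
\[
\Pi\sigma=I,\qquad\Pi\tilde p=p\Pi,\qquad\Pi\fn E=0,\qquad W|_E-\tilde W\in\fn,
\]
such that the following hold for $y^\perp=y-J\Pi y$.
\begin{enumerate}
\item $\|P_Vy^\perp\|\leq\tau\|y^\perp\|$ for $y\in E$, and $\|(\sigma k)^\perp\|\leq2\|k\|_\omega$ for $k\in K$.
\item $\Pi y=Y(W)$ for some $Y\in H^2_K(\D)$ with $\|Y\|_\omega\leq2\|y^\perp\|$.
\item $\|(\tilde py)^\perp\|\leq2\|p\|_\omega\|y^\perp\|$.
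\item If $p$ is subordinate to $\Pi y$, there is $c\in\tilde p+\fn$ with $\|cy-\sigma p\Pi y\|\leq Cr(p)\|y\|$, where $C$ is absolute.
\item There is a strict weight $\ft$ on $K\oplus(E/\fn E)$, which we also regard as a weight on $K\oplus E$, such that $\|p\oplus c\|_\ft\leq|p|$ for $c\in\tilde p+\fn$, and
\[
\|(\Pi y,y)\|_\ft\leq\tau\|y\|,\qquad|k-\Pi y|\leq\tau\|Y\|_\ft\ \text{ whenever }(k,y)=Y(X).
\]
\end{enumerate}
The same is true with the roles of $X$ and $W$ interchanged.
\end{prop}

\begin{proof}
Let $(f_\lambda)_{\lambda=1}^d$ be an eigenbasis of $K$, with $Xf_\lambda=x_\lambda f_\lambda$, $Wf_\lambda=w_\lambda f_\lambda$ and $pf_\lambda=p_\lambda f_\lambda$. Choose $\ep$ small, and then $\delta$ small. The symbol $o(1)$ refers to $\delta\to0$ with $\ep$ fixed.

Factor $\omega=\Theta^*\Theta$, with $\Theta(\zeta):K\to\C^d$ invertible on $\overline\D$. Fix $n'$ with $4^{-n'}\leq\delta$. Apply Lemma \ref{lem: channels} with a projection $P$ such that $V\subseteq\cld\otimes P\cld$. Define $\Xi:H^2_K(\D)\to\clh$ by
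\[
(\Xi Y)(i,\cdot)=\sum_\mu(\Theta X^iY)_\mu e_\mu,
\]
and put $[Y]^2=\sum_i(i+1)\|\Theta X^iY\|_\theta^2$. Multiplication by $\Theta p\Theta^{-1}$ is lower triangular and has norm $\|p\|_\omega$, and $\theta$ is decreasing. Hence $\|\Theta pY\|_\theta\leq\|p\|_\omega\|\Theta Y\|_\theta$, and so
\begin{equation}\label{eq: bracket}
[pY]\leq\|p\|_\omega[Y],\qquad\|\Theta Y\|_\theta\leq[Y]\leq\tfrac43\|Y\|_\omega.
\end{equation}
Moreover, $\|\Xi Y\|^2=[Y]^2+o(1)\|Y\|^2$ and $\|P_V\Xi\|=o(1)$.

Put $v_\lambda=Jf_\lambda+\Xi f_\lambda$. These are finite vectors with $Xv_\lambda=x_\lambda v_\lambda$, and for $Y=\sum Y_\lambda f_\lambda$ we have
\[
\sum_\lambda Y_\lambda(w)v_\lambda=JY(W)+\Xi Y.
\]
Let $n_0\geq n'$ exceed the supports of the $e_\mu$, and let $V_1=V+\operatorname{ran}\Xi$. For $\lambda=1,\ldots,d$ in turn, apply Lemma \ref{lem: circle} to $x_\lambda,w_\lambda,V_\lambda,v_\lambda$ to obtain $g_\lambda$, and put $V_{\lambda+1}=V_\lambda+[g_\lambda]$. By part (2) of that lemma, $[g_\lambda]\cap V_\lambda=0$. Joint eigenspaces are one dimensional, so the spaces $[g_\lambda]$ have disjoint joint spectra. Let $E=[\sum g_\lambda]$ be their direct sum. For $y=\sum y_\lambda\in E$ define
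\[
\tilde py=\sum p_\lambda y_\lambda,\qquad\Pi y=\sum(\res y_\lambda)(x_\lambda)f_\lambda,\qquad\sigma f_\lambda=g_\lambda.
\]
The algebraic assertions are immediate.

The vectors $u_\lambda=y_\lambda-P_{V_\lambda}y_\lambda$ lie in the mutually orthogonal spaces $V_{\lambda+1}\ominus V_\lambda$. Let $u=\sum u_\lambda$. Lemma \ref{lem: circle}(2) provides $Y=\sum Y_\lambda f_\lambda$ with $\ep\|Y_\lambda\|\leq C\|u_\lambda\|$ and
\[
y=JY(W)+\Xi Y+u+o(1)\|u\|,\qquad\Pi y=Y(W)+o(1)\|u\|.
\]
Therefore
\begin{equation}\label{eq: perp}
y^\perp=\Xi Y+u+o(1)\|u\|,\qquad\|y^\perp\|^2=(1+o(1))\big([Y]^2+\|u\|^2\big).
\end{equation}
This gives the first part of (1), and hence $\|y^\perp\|\leq2\|y\|$. The second part follows from \eqref{eq: bracket} and $(\sigma k)^\perp=\Xi k+O(\ep)|k|$.

For (2), let $F$ be the Taylor polynomial of degree $n'$ of $\Theta Y$. Then $\|\Theta^{-1}F\|_\omega\leq(1+o(1))[Y]$ and $(\Theta^{-1}F)(W)=\Pi y+o(1)\|u\|$. Adding a constant of norm $o(1)\|u\|$ to $\Theta^{-1}F$ gives the required function.

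For (3), note that \eqref{eq: perp} holds for $\tilde py$ with $pY$ and $\sum p_\lambda u_\lambda$ in place of $Y$ and $u$. Now use \eqref{eq: bracket} and $r(p)\leq\|p\|_\omega$.

For (4), consider $\lambda$ with $p_\lambda\neq0$. Then $\res y_\lambda\neq0$. Let $Y_\lambda'$ be the Taylor polynomial of degree $n_0$ of $Y_\lambda$, minus the value of that polynomial at $w_\lambda$. Then
\[
(Y_\lambda-Y_\lambda')v_\lambda=(\res y_\lambda)(x_\lambda)v_\lambda+o(1)\|u\|.
\]
Lemma \ref{lem: circle}(3) gives a polynomial $c_\lambda$, nilpotent on $[g_\lambda]$, with $c_\lambda y_\lambda=Y_\lambda'v_\lambda+u_\lambda'+o(1)\|u\|$. Here $u_\lambda'\in V_{\lambda+1}\ominus V_\lambda$ and $\|u_\lambda'\|\leq C\|u_\lambda\|$. Let $c$ act as $p_\lambda(1-c_\lambda)$ on these summands and as zero on the others. Then
\[
cy-\sigma p\Pi y=\sum p_\lambda(u_\lambda-u_\lambda')+O(\ep)|p\Pi y|+o(1)r(p)\|u\|.
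\]
The sum is orthogonal. By (2), $|p\Pi y|$ is at most $r(p)\|y\|$ times a constant independent of $\ep$. This proves (4).

For (5), write $Y=\sum\zeta^j(k_j,y_j)$ and $Z_\lambda=\sum_jz^j\res y_{j,\lambda}$. With $\tau'$ a small absolute multiple of $\tau$, set
\[
\|Y\|_\ft^2=\frac{4}{\tau^2}\sum_j|k_j-\Pi y_j|^2+(\tau'\ep)^2\sum_\lambda\Big(\|Z_\lambda\|^2+\sum_j\|\res y_{j,\lambda}\|^2\Big).
\]
The term $\|Z_\lambda\|^2$ comes from the weight $|(\res y_\lambda)(\zeta)|^2$, $\zeta\in\T$. So $\ft$ is a weight, and it is strict modulo $\fn E$, which is the common kernel of the residues. An element of $\tilde p+\fn$ multiplies $\res y_\lambda$ by $p_\lambda$, which gives $\|p\oplus c\|_\ft\leq|p|$. The bound for $(\Pi y,y)$ follows from $\ep\|\res y_\lambda\|\leq C\|u_\lambda\|$. Finally, if $(k,y)=Y(X)$, then $\res y_\lambda=Z_\lambda^\sharp$, while $\sum Z_\lambda(x_\lambda)f_\lambda=\sum X^j\Pi y_j$. By \eqref{eq: remainder},
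\[
k-\Pi y=\sum_jX^j(k_j-\Pi y_j)+o(1)\|Y\|_\ft,
\]
and the last inequality follows since $|X|<1/4$.
\end{proof}

Once finitely many of the operators $c$ have been selected, the nilpotent structure can be perturbed away.

\begin{lem}\label{lem: smoothing}
Let $E=[g]$ be finite dimensional, and let $Z=E/\fn E$. There are invariant subspaces $E_t\subseteq\clh$ spanned by joint eigenvectors, isomorphisms $U_t:E\to E_t$ tending to the inclusion $E\to\clh$, and surjections $\varrho_t:E_t\to Z$ with invariant kernels, such that $\varrho_tU_t$ tends to the quotient map.
\end{lem}

\begin{proof}
Let $(X_t,W_t)$ be simultaneously diagonalizable pairs on $E$ tending to $(X|_E,W|_E)$. Put $(U_ty)(i,j)=(X_t^iW_t^jy)(0,0)$ and $E_t=U_tE$. Then $U_t$ intertwines $(X_t,W_t)$ with $(X,W)$, and it tends to the inclusion because the spectral radii are less than $1$. Identify $Z$ with the functions on the joint spectrum of $E$. For each point of this spectrum choose a joint eigenvalue of $(X_t,W_t)$ tending to it. Let $\varrho_t(qU_tg)$ be the list of values of $q$ at the chosen points. A basis $q_1g,\ldots,q_Dg$ of $E$ yields the basis $q_1U_tg,\ldots,q_DU_tg$ of $E_t$, so $\varrho_t$ is defined on all of $E_t$ and has the stated properties.
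\end{proof}

\section{Mixing}\label{sec: mixing}

We first record the data carried from one step of the construction to the next.

\begin{defn}\label{def: stage}
A \textit{stage} consists of the following objects:
\begin{itemize}
\item a diagonal system $K$ with Hilbert norms $|\cdot|\leq G$, and a finite dimensional invariant subspace $E\subseteq\clh$ with an operator $A$, such that $K\oplus E$ is a diagonal system;
\item linear maps $\sigma:K\to E$ and $\Pi:E\to K$, and a weight $\ft$ on $K\oplus E$;
\item a domain $\Omega\subseteq\D$ containing the spectrum of $A$ on $K\oplus E$, and a finite family $\clp$ of polynomials with constants $C_P\geq2$;
\item numbers $\kappa\geq5$ and $0<\tau\leq1/2$, and an ordering $(S,T)$ of $X$ and $W$.
\end{itemize}
They are subject to four conditions.
\begin{enumerate}
\item[(S1)] $|X|,|W|<1/4$ on $K$, $r(T|_E)<1/4$, and $\|T\|_\ft<1/4$.
\item[(S2)] $\Pi\sigma=I$, $\|\sigma k\|\leq\kappa G(k)$, and $|\Pi y|\leq\kappa\|y\|$.
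\item[(S3)] $\|(\Pi y,y)\|_\ft\leq\tau\|y\|$, and $|k-\Pi y|\leq\tau\|Y\|_\ft$ whenever $(k,y)=Y(S)$.
\item[(S4)] For $P\in\clp$: $|P|<1$ on $\Omega$, $|P(A)|<C_P$ on $K$, and $\|P(A)\|_\ft<C_P$.
\end{enumerate}
\end{defn}

\begin{defn}
A pair $(a,e)$ of vectors in $K$ is \textit{admissible} if $1<|a|<2$ and $G(e)<2$. It is \textit{$(\eta,C,r)$-solved} if for every $k\in K$ there is $p\in\cla(K)$, subordinate to $k$, with
\[
|p|<C,\qquad r(p)<r,\qquad G(pk-e)^2<\eta+16|k-a|^2.
\]
\end{defn}

When $|k-a|\geq1/2$ we can always take $p=0$. The next proposition solves any given pair. It also preserves earlier solutions with almost the same constant $C$, which is essential.

\begin{prop}\label{prop: mixing}
Suppose we are given a stage, a finite list of admissible pairs, and $\delta,r'>0$. There are a diagonal system $K'$ with Hilbert norms $|\cdot|\leq G'$, a strict weight $\omega$ on $K'$, a map $J:K'\to\clh$ intertwining $X$ and $W$, and linear maps
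\[
\pi:K'\to K,\qquad\mu:K'\to E,\qquad\iota:E\to K'
\]
with the following properties. We write $k'=\iota\sigma k$ for $k\in K$.
\begin{enumerate}
\item[(M1)] On $K'$ we have $|X|,|W|<1/4$ and $\|T\|_\omega<1/2$, and the spectrum of $A$ lies in $\Omega$. Also $|P(A)|<C_P$ and $\|P(A)\|_\omega<C_P$ for $P\in\clp$.
\item[(M2)] $\mu\iota=I$ and $\|\iota y\|_\omega\leq2\tau\|y\|$. Moreover $|k|\leq|k'|\leq(1+\delta)|k|$ and $G'(k')\leq(1+\delta)G(k)$.
\item[(M3)] $(\|\mu q\|^2+4\|q\|_\omega^2)^{1/2}\leq\kappa(1+5\tau)G'(q)$.
\item[(M4)] If $q=Y(S)$ with $Y\in H^2_{K'}(\D)$, and $P\in\clp$, then
\begin{gather*}
\|Jq-\mu q\|+\|\mu P(A)q-P(A)\mu q\|\leq\delta\|Y\|_\omega,\\
|\pi q-\Pi\mu q|\leq2\tau\|Y\|_\omega,\qquad|\pi q|^2\leq|q|^2\leq|\pi q|^2+4\|Y\|_\omega^2.
\end{gather*}
\item[(M5)] For each listed pair, $(a',e')$ is admissible, and it is $(\delta,C,r')$-solved for some $C$. If $(a,e)$ is $(\eta,C,r)$-solved for given $\eta$, $C\geq2$ and $r\leq1/4$, then $(a',e')$ is $(\eta+150r^2+\delta,C+\delta,r')$-solved.
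\end{enumerate}
\end{prop}

\begin{proof}
Decreasing $\delta$, we may assume that (M2) implies the admissibility in (M5).

\smallskip
\noindent\textit{Step 1: a chain of copies of $K$.} Let $(f_\nu)$ be an eigenbasis of $K$. Choose a large integer $m$, and distinct points $\xi_{i\nu}\in\T$ for $1\leq i\leq m$. Let $F_{i\nu}$ be as in Lemma \ref{lem: peak}(1), with $t=2$. By Lemma \ref{lem: peak}(2), there are functions $\phi_A,\phi_X,\phi_W$, with values in $\Omega,\frac14\D,\frac14\D$, whose values at $\xi_{i\nu}$ are the eigenvalues of $A,X,W$ on $f_\nu$. Choose a small $\ep$, then points $\zeta_{i\nu}$ close to $\xi_{i\nu}$, and then a large $M$. Let $K_1=\clt_M$, with $A,X,W$ acting as multiplication by these three functions. Define
\[
\pi_iq=\sum_\nu\ell_{i\nu}(q)f_\nu,\qquad\pi=\frac1m\sum_i\pi_i,\qquad|q|_\flat^2=\frac1m\sum_i|\pi_iq-\pi q|^2+\ep^2\|q\|^2,
\]
and put $|q|_1^2=|\pi q|^2+|q|_\flat^2$ and $G_1(q)^2=G(\pi q)^2+|q|_\flat^2$. Since $|\cdot|\leq G$,
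\begin{equation}\label{eq: average}
|q|_1^2=\frac1m\sum_i|\pi_iq|^2+\ep^2\|q\|^2,\qquad G_1(q)^2\leq\frac1m\sum_iG(\pi_iq)^2+\ep^2\|q\|^2.
\end{equation}

By \eqref{eq: ell}, each $\pi_i$ intertwines $A,X,W$ up to errors which are small compared with $\ep\|q\|$. Hence, for both $|\cdot|_1$ and $|\cdot|_\flat$, the norms of $X$ and $W$ are less than $1/4$ and the norm of $P(A)$ is less than $C_P$. By (I) there is a linear map $\Delta:K\to K_1$ with $\pi_i\Delta=I$ for all $i$, and $\ep\|\Delta\|$ is small.

We impose one more condition. The points are chosen in the order $i=1,\ldots,m$. After choosing the $i$-th group, fix an integer $n_i\geq1$ so large that
\begin{equation}\label{eq: order}
q\in\zeta^{n_i}H^2(\D),\quad\ep\|q\|\leq3\quad\Longrightarrow\quad|\pi_iq|<1/2.
\end{equation}
We then require $|\zeta_{l\nu}|^{2n_i}\geq1/2$ for all $l>i$.

Let $(a,e)$ be a listed pair, and let $|q-\Delta a|_1\leq1/2$. Then $|q|_1<3$. By \eqref{eq: average}, there is a first index $i$ with $|\pi_iq|\geq1/2$. By \eqref{eq: order}, $q$ vanishes at $0$ to order less than $n_i$, so that
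\[
\zeta^{2n_i}K_1\subseteq\zeta q^2K_1.
\]
For $l<i$ we have $|\pi_lq-a|>1/2$, and therefore $G(e)^2<16|\pi_lq-a|^2$. We now construct two elements $c\in\zeta qK_1$, one for each assertion of (M5).

First, by (I) there is $h\in\zeta^{2n_i}K_1$, with $\ep\|h\|$ small, such that $\pi_lh=e$ for $l>i$ and $\pi_lh=0$ for $l\leq i$. Write $h=cq$ with $c\in\zeta qK_1$. The copy $l=i$ contributes at most $4/m$ in \eqref{eq: average}, so
\begin{equation}\label{eq: solve}
G_1(cq-\Delta e)^2<\eta_1+16|q-\Delta a|_1^2
\end{equation}
with $\eta_1=\delta/2$.

Second, suppose that $(a,e)$ is $(\eta,C,r)$-solved. Let $p_l$ be an operator which works for the vector $\pi_lq$, with eigenvalues $p_{l\nu}$, and put
\[
c=\sum_{l>i}\sum_\nu p_{l\nu}(\zeta/\zeta_{l\nu})^{2n_i}F_{l\nu}.
\]
Then $\|c\|_\infty\leq4r$. Up to small errors, $c(\zeta_{l\nu})$ equals $p_{l\nu}$ for $l>i$ and $0$ for $l\leq i$. By \eqref{eq: ell}, $c$ acts on the $l$-th copy almost as $p_l$ or as $0$. Also $\ep\|cq\|\leq12r$. Thus \eqref{eq: average} gives $|c|_1<C+\delta/2$ for the operator norm, and gives \eqref{eq: solve} with $\eta_1=\eta+150r^2+\delta/2$.

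In both cases $c=\zeta bq$ for some $b\in K_1$. For fixed $b$ the inequalities are open conditions on $q$. By compactness, finitely many $b$ suffice. In particular the operators $c$ of the first kind are bounded, and we fix a bound $C\geq2$ for them.

\smallskip
\noindent\textit{Step 2: splitting the chain.} Keep the vector space $K_1$, its norms, and the polynomials of degree less than $M$ that represent $A,X,W$ and the elements $b$. Replace the relation $\zeta^M=0$ by $\zeta^M=\rho^M$, with $\rho>0$ small. Multiplication depends continuously on $\rho$, so the estimates of Step 1 persist. Now $K_1$ is the algebra of functions on the roots $\lambda$ of $\zeta^M-\rho^M$. For $q$ and $c=\zeta bq$ as above, and for every $q_1\in K_1$, we have
\begin{equation}\label{eq: rho}
|c(\lambda)|\leq C_2\rho|q(\lambda)|,\qquad|q_1(\lambda)|\leq C_2|q_1|_1,
\end{equation}
with $C_2$ independent of $\rho$. In particular $r(c)<r'$. Choose a small $\vartheta>0$, and call $\lambda$ \textit{good} for $q$ if $|q(\lambda)|\geq\vartheta$. Each $q$ under consideration has a good root, as $|q|_1\geq1/2$. We replace $c(\lambda)$ by zero at the other roots. This is a small change.

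\smallskip
\noindent\textit{Step 3: attaching $E$.} Let $(h_\nu)$ be an eigenbasis of $E$, and take distinct points $\xi_\nu\in\T$. For each root $\lambda$, Lemma \ref{lem: peak} gives a map $\psi_\lambda$, holomorphic near $\overline\D$ and with values in $\Omega\times\D\times\frac14\D$, with the following values. At $0$ it equals the joint eigenvalue of $(A,S,T)$ at $\lambda$, and at $\xi_\nu$ it equals the joint eigenvalue on $h_\nu$. Choose a small $\ep'$, then points of $\D$ close to the $\xi_\nu$, with functionals $\ell_\nu$, and then a large $M'$. Put
\[
K'=K_1[u]/(u^{M'})=\bigoplus_\lambda\clt_{M'},
\]
and let $(A,S,T)$ act on the summand $\lambda$ as multiplication by $\psi_\lambda(u)$. Write $q=(q_\lambda)=\sum_ju^jq^{(j)}$ with $q^{(j)}\in K_1$, and let $\|q\|_*^2=\sum\|q_\lambda\|^2$. Define
\[
\pi q=\pi q^{(0)},\qquad\mu q=\sum_{\lambda,\nu}\ell_\nu(q_\lambda)h_\nu.
\]
By \eqref{eq: ell}, $\mu$ intertwines $A,X,W$ up to errors which are small compared with $\ep'\|q\|_*$. By (I), for each $\lambda$ it has a right inverse with range in the part $u\clt_{M'}$ of the summand $\lambda$. These maps and $\mu$ are bounded for $\|\cdot\|_*$, independently of $\ep'$, of the points and of $M'$. Using one of the right inverses, define $\iota y\in\Delta\Pi y+uK'$ so that $\mu\iota y=y$.

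Fix $L$ with $\|y\|+\|(0,y)\|_\ft\leq\tau L\|y\|$ for $y\in E$. Choose a small $s>0$, and set
\begin{align*}
|q|^2&=|q^{(0)}|_1^2+\sum_{j\geq1}s^{2\cdot3^j}\|q^{(j)}\|_*^2,\\
G'(q)^2&=G(\pi q)^2+|q|^2-|\pi q|^2+\ep'^2\|q\|_*^2+L^2\|\mu q-\sigma\pi q\|^2,\\
\|Y\|_\omega^2&=\|(\pi Y,\mu Y)\|_\ft^2+\sum_j\big(|Y_j^{(0)}|_\flat^2+\ep'^2\|Y_j\|_*^2\big).
\end{align*}
As $s\to0$, the norm $|\cdot|$ has two properties.
\begin{enumerate}
\item[(a)] An element $b$ of a $\|\cdot\|_*$-bounded subset of $K'$ acts as multiplication by $b^{(0)}$, up to $o(1)$ in operator norm. The operator norm of $b^{(0)}$ on $K'$ is $|b^{(0)}|_1$, because its norm on $uK'$ is its spectral radius.
\item[(b)] For $v,v'\in uK'$ we have $|vv'|\leq o(1)|v||v'|$, because $3^{i+j}>3^i+3^j$ for $i,j\geq1$. By \eqref{eq: rho}, multiplication by $v$ therefore has operator norm at most $(C_2+o(1))|v|$.
\end{enumerate}

We verify (M1)--(M4). The bounds for $|\cdot|$ in (M1) follow from (a). The bounds for $\omega$ hold for each of its three terms, up to the intertwining errors of $\pi$ and $\mu$. Those errors are small compared with the terms $\ep\|q^{(0)}\|$ and $\ep'\|q\|_*$, both of which $\omega$ dominates pointwise on $\T$.

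For (M2), note that $(\pi\iota y,\mu\iota y)=(\Pi y,y)$, to which (S3) applies, and that $\pi k'=k$ and $\mu k'=\sigma\pi k'$. All the remaining terms in the three norms are small.

For (M3), write $(\pi q,\mu q)=(\Pi\sigma\pi q,\sigma\pi q)+(0,\mu q-\sigma\pi q)$. This gives
\[
\|\mu q\|\leq\kappa G(\pi q)+\tau G'(q),\qquad\|(\pi q,\mu q)\|_\ft\leq\tau(\kappa+1)G'(q).
\]
The rest of $\|q\|_\omega^2$ is at most $G'(q)^2-G(\pi q)^2$, and (M3) follows.

For (M4), define $(Jq)(i,j)=(\mu X^iW^jq)(0,0)$. The powers of $X$ and $W$ decay geometrically on $E$ and on $(K',\|\cdot\|_*)$, at a rate fixed before $\ep'$. By dominated convergence,
\[
\sum_{i,j}(i+1)(j+1)\|\mu X^iW^j-X^iW^j\mu\|^2
\]
is small compared with $\ep'^2$. This gives the first inequality. In the same way, $(\pi q,\mu q)$ differs from $(\pi Y,\mu Y)(S)$ by a small multiple of $\|Y\|_\omega$, so (S3) gives the second. For the third, $|q^{(0)}|_\flat^2\leq\frac{16}{15}\|Y\|_\omega^2$ because $|S|_\flat<1/4$, and the terms containing $s$ are small.

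We turn to (M5). Let $|q-a'|\leq1/2$, and write $q=q^{(0)}+v$. Then $|q^{(0)}-\Delta a|_1\leq|q-a'|$ and $|v|\leq3$. Let $c$ be the element obtained for $q^{(0)}$ in Step 2. Using the right inverse of $\mu$ at a good root, choose $h\in uK'$ so that $o=cq^{(0)}+h$ satisfies $\mu o=\sigma\pi o$. The norm $\|o-e'\|_*$ is bounded independently of $\ep'$ and $s$. Hence $G'(o-e')^2$ exceeds $G_1(cq^{(0)}-\Delta e)^2$ by a small amount.

The element $q$ is invertible in every good summand, and $o$ vanishes in the others. Let $p=o/q$ in the good summands and $p=0$ in the others. Then $pq=o$ and $r(p)=r(c)<r'$. In the good summands,
\[
p=\Big(c+\frac{h}{q^{(0)}}\Big)\sum_{j<M'}\Big(-\frac{v}{q^{(0)}}\Big)^j.
\]
By (a) and (b), the operator $p$ equals $c-(c/q^{(0)})v+o(1)$ as $s\to0$, uniformly in $q$. By \eqref{eq: rho} and (b), its norm is at most $|c|_1+3C_2^2\rho+o(1)$. This gives all the inequalities in (M5).

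\smallskip
\noindent\textit{Step 4: splitting again.} Cover the ball $|q-a'|\leq1/2$ by finitely many compact sets, on each of which a single $p$ satisfies these inequalities and $q$ is invertible in every summand where $p\neq0$. Replace the relation $u^{M'}=0$ by $u^{M'}=\rho'$, with $\rho'>0$ small. The algebra $K'$ becomes semisimple, and each $p$ becomes subordinate to the vectors $q$ of its set. Perturb $A$ slightly within this algebra to make its spectrum simple, and define $J$ by the same formula as before. The estimates involving multiplication were obtained with room to spare, and $\omega$ is strict, so they all persist.
\end{proof}

\section{Maximal submodules}\label{sec: limit}

We now construct a sequence of stages, indicated by a subscript $n$, and prove Theorem \ref{thm: bidisc}. Write $A_n$ for the operator $A$ on $E_n$, let $Q_n=P_{E_n}$, and put $V_n=E_1+\cdots+E_n$. For $k\in K_n$ and $N>n$, let $k_N\in K_N$ be its image under the successive maps $k\mapsto k'$.

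\subsection{The induction}
Suppose that stage $n$ has been constructed. Choose a finite set $\cln_n$ of admissible pairs in $K_n$ which is $2^{-n}$-dense, for the norm $G_n$, in the set of all admissible pairs. Put
\[
\delta_n=2^{-n}\big(1+\max\{\|P(A_m)\|:m\leq n,\ P\in\clp_m\}\big)^{-1}.
\]
Apply Proposition \ref{prop: mixing}, with $r'=2^{-n-1}$ and a small $\delta\leq2^{-n}$, to $\cln_n$ and the images of $\cln_1,\ldots,\cln_{n-1}$. This gives $K_{n+1}=K'$ and $\iota_n=\iota$. We use the first part of (M5) for the pairs in $\cln_n$ and the second part for the older pairs. As a result, for $(a,e)\in\cln_m$ and every $N>m$,
\begin{equation}\label{eq: solved}
(a_N,e_N)\ \text{ is }(\eta_m,C(a,e),2^{-N})\text{-solved},
\end{equation}
where $\eta_m=O(2^{-m})$ and $C(a,e)\geq2$ do not depend on $N$.

Let $M_{n+1}\geq1$ be a bound for $\mu:(K_{n+1},|\cdot|)\to E_n$, and choose
\[
\tau_{n+1}\leq2^{-n-1}/\max(M_2,\ldots,M_{n+1}).
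\]
Apply Proposition \ref{prop: cover} to $K_{n+1}$, $\omega$ and $J$, with $(T,S)$ in the roles of $(X,W)$, with $V=V_n+JK_{n+1}$, and with a small tolerance less than $\tau_{n+1}$. This gives $E_{n+1}$, $\sigma_{n+1}$, $\Pi_{n+1}$ and $\ft_{n+1}$, and we put $A_{n+1}=\tilde A$. In the new stage, $S$ and $T$ are interchanged.

Let $y\in E_{n+1}$ be a unit vector, and let $q=\Pi_{n+1}y$. By Proposition \ref{prop: cover}(1),(2) and (M4), up to small errors,
\[
Q_ny=Jq=\mu q,\qquad y-Q_ny=y^\perp,\qquad P_{V_n}y^\perp=0.
\]
Likewise, for $P\in\clp_n$, the vector $D=P(A_{n+1})y-P(A_n)Q_ny$ equals $(P(A_{n+1})y)^\perp$ up to a small error. Using also Proposition \ref{prop: cover}(3) and (M1), we obtain
\begin{gather}
\|P_{V_n}(y-Q_ny)\|<\delta_n,\qquad\|P_{V_n}D\|<\delta_n,\qquad\|D\|<2C_P\|y-Q_ny\|+\delta_n,\label{eq: blocks}\\
|\Pi_{n+1}y|>|\Pi_nQ_ny|-5\tau_n,\qquad\|Q_ny\|<M_{n+1}|\Pi_{n+1}y|+\delta_n.\label{eq: faithful}
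\end{gather}
By (M2) and Proposition \ref{prop: cover}(1),
\begin{equation}\label{eq: near}
\|\sigma_{n+1}\iota_ny-y\|<5\tau_n\|y\|\qquad(0\neq y\in E_n).
\end{equation}
By (M3) and (M4), the inequalities in (S2) hold strictly with $\kappa_{n+1}=\kappa_n(1+6\tau_n)$. Indeed, up to small errors, $\|\sigma_{n+1}k\|^2\leq\|\mu k\|^2+4\|k\|_\omega^2$, and
\[
|q|\leq\big(\kappa_n^2\|\mu q\|^2+16\|y^\perp\|^2\big)^{1/2}+4\tau_n\|y^\perp\|.
\]
Conditions (S1) and (S3), and (S4) for $P\in\clp_n$, follow from (M1) and Proposition \ref{prop: cover}. The numbers $\kappa_n$ are bounded by an absolute constant, which we call $\kappa$.

Put $N=n+1$. Let $(a,e)\in\cln_m$ with $m<N$, and let $y\in E_N$ with $\|y\|\leq N$. Take $p$ as in \eqref{eq: solved} for the vector $\Pi_Ny$. Proposition \ref{prop: cover}(4) gives $c\in\tilde p+\fn$ with
\begin{equation}\label{eq: reach}
\|cy-\sigma_Ne_N\|<\kappa\big(\eta_m+16|\Pi_Ny-a_N|^2\big)^{1/2}+CN2^{-N},
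\end{equation}
where $C$ is absolute. By compactness, finitely many operators $p\oplus c$ suffice. Each has spectral radius less than $1$, and $\|p\oplus c\|_{\ft_N}\leq|p|<C(a,e)$.

Express $A_N$ and these finitely many $c$ as polynomials in $X$ and $W$. Replace $E_N$ by a nearby space $E_t$ from Lemma \ref{lem: smoothing}. Transfer $\Pi_N$ and $\ft_N$ by means of $\varrho_t$, and replace $\sigma_N$ by $U_t\sigma_N(\Pi_NU_t\sigma_N)^{-1}$. Every polynomial in $X,W$ induces an operator on $Z$ close to the original one, and $\ft_N$ is strict on $K_N\oplus Z$. So all the preceding strict inequalities persist. A further small perturbation of $A_N$, diagonal in the basis of joint eigenvectors, makes $K_N\oplus E_N$ a diagonal system with spectrum in $\Omega_n$.

Finally, join the eigenvalues of $A$ on $K_N\oplus E_N$ by a simple arc in $\Omega_n$. By Mergelyan's theorem and Lagrange interpolation, each of the selected operators $p\oplus c$ equals $P(A)$ for a polynomial $P$ with $|P|<1$ on the arc. Add these polynomials to $\clp_n$, with $C_P=C(a,e)$, to form $\clp_N$. Let $\Omega_N\subseteq\Omega_n$ be a connected open neighbourhood of the arc on which they all have modulus less than $1$. This completes stage $N$.

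Stage $1$ is obtained by the same covering and perturbation, starting from $K_1=\C$ with $A=X=W=0$, $G_1=|\cdot|$, $\omega=1$ and $J1=d_0\otimes d_0$. We take $\kappa_1=5$, $\tau_1=1/2$ and $\Omega_1=\D$, and let $\clp_1$ consist of $P(\alpha)=\alpha$ with $C_P=2$.

\subsection{The limit}
Define
\[
E=\{y\in\clh:Q_ny\to y\}=\{y\in\clh:\dist(y,E_n)\to0\}.
\]
This is a closed invariant subspace. By \eqref{eq: near}, each unit vector of $E_n$ is within $O(2^{-n})$ of $E$. In particular $\dim E\geq2$.

\begin{lem}\label{lem: operator}
The formula $Ay=\lim A_nQ_ny$ defines a bounded operator on $E$ which commutes with $X$ and $W$. There is an absolute constant $C$ such that, for $P\in\clp_n$ and $y\in E$,
\begin{equation}\label{eq: tail}
\|P(A)y-P(A_n)Q_ny\|\leq C_P\big(2\|y-Q_ny\|+C2^{-n}\|y\|\big).
\end{equation}
\end{lem}

\begin{proof}
Let $N>n$, and let $y\in E_N$ be a unit vector. Put $y_N=y$ and $y_k=Q_ky_{k+1}$ for $n\leq k<N$. By \eqref{eq: blocks}, both
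\[
y_{k+1}-y_k\qquad\text{and}\qquad D_k=P(A_{k+1})y_{k+1}-P(A_k)y_k
\]
lie within $\delta_k$ of $V_{k+1}\ominus V_k$, and $\|D_k\|\leq2C_P\|y_{k+1}-y_k\|+\delta_k$. The spaces $V_{k+1}\ominus V_k$ are mutually orthogonal. With $\bar\delta=\sum_{k\geq n}\delta_k$, we obtain
\[
\|P(A_N)y-P(A_n)y_n\|\leq2C_P(\|y-y_n\|+2\bar\delta)+2\bar\delta,\qquad\|y_n-Q_ny\|\leq\bar\delta.
\]
Since $\bar\delta(1+\|P(A_n)\|)\leq2^{1-n}$, this proves \eqref{eq: tail} for $y\in E_N$, with $A_N$ in place of $A$.

Take $P(\alpha)=\alpha$. The case $n=1$ shows that the $A_N$ are uniformly bounded. For $y\in E$, the inequality applied to $Q_Ny$ shows that $(A_NQ_Ny)$ is a Cauchy sequence. Its limit lies in $E$, and $A_Ny_N\to Ay$ whenever $y_N\in E_N$ and $y_N\to y$. The commutation relations and \eqref{eq: tail} now follow by letting $N\to\infty$.
\end{proof}

\begin{lem}\label{lem: faithful}
For each nonzero $y\in E$, the sequence $|\Pi_nQ_ny|$ has a positive limit.
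\end{lem}

\begin{proof}
Let $\|y\|=1$ and $t_n=|\Pi_nQ_ny|$, so that $t_n\leq\kappa$. For $N>n$, put $y_N=Q_Ny$ and $y_k=Q_ky_{k+1}$ for $k<N$. Iterating \eqref{eq: faithful} gives
\[
t_N\geq|\Pi_ny_n|-5\sum_{k\geq n}\tau_k\geq|\Pi_ny_n|-10\cdot2^{-n}/M_n.
\]
As in the preceding proof, $\|y_k-Q_kQ_Ny\|=O(2^{-k})$. Hence $\liminf t_N\geq t_n-O(2^{-n})$, so the limit exists. The second inequality in \eqref{eq: faithful} gives
\[
M_n\lim_Nt_N\geq\|Q_{n-1}y\|-O(2^{-n}),
\]
and the right side is positive for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bidisc}]
By \eqref{eq: near}, for $k\in K_n$ the limit $\hat k=\lim_N\sigma_Nk_N$ exists, belongs to $E$, and satisfies
\[
\|\hat k-\sigma_nk\|=O(2^{-n})\|\sigma_nk\|.
\]
For $y\in E$ put $b_n=\iota_{n-1}Q_{n-1}y\in K_n$. Then $\sigma_nb_n\to y$ and $\hat b_n\to y$. In particular the vectors $\hat k$ are dense in $E$.

Fix a nonzero $y\in E$, and let $F$ be the closed $A$-invariant subspace that it generates. By Lemma \ref{lem: faithful}, we may scale $y$ so that $|\Pi_nQ_ny|\to3/2$. Then $|b_n|\to3/2$ as well, because
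\[
|b_n-\Pi_nQ_ny|\leq\kappa\|\sigma_nb_n-Q_ny\|\to0.
\]
Let $k$ belong to some $K_l$. We show that $\hat k\in F$. By (M2), after scaling $k$ we have $G_m(k_m)<2$ for all $m>l$. For large $m$ the pair $(b_m,k_m)$ is then admissible. Choose $(a,e)\in\cln_m$ within $2^{-m}$ of it.

For each large $N$, \eqref{eq: reach} gives $P\in\clp_N$ with $C_P=C(a,e)$ and
\[
\|P(A_N)Q_Ny-\sigma_Ne_N\|\leq\kappa\big(\eta_m+16\kappa^2\|Q_Ny-\sigma_Na_N\|^2\big)^{1/2}+CN2^{-N}.
\]
The polynomial $P$ depends on $N$, but $C_P$ does not. So \eqref{eq: tail} shows that $\|P(A)y-P(A_N)Q_Ny\|\to0$ as $N\to\infty$. Consequently
\[
\dist(\hat e,F)\leq\kappa\big(\eta_m+16\kappa^2\|y-\hat a\|^2\big)^{1/2}.
\]
As $m\to\infty$, we have $\hat a\to y$, $\hat e\to\hat k$ and $\eta_m\to0$. Thus $\hat k\in F$, and so $F=E$.

Therefore $A$ has no nontrivial closed invariant subspace. Since $\dim E\geq2$, it has no eigenvector, and $E$ is infinite dimensional. This proves Theorem \ref{thm: bidisc}, and with it Theorem \ref{thm: main}.
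\end{proof}

\section{Concluding remarks}\label{sec: remarks}

\subsection{Hyperinvariant subspaces}
The map $y\mapsto(y(i_1+i_2,j_1+j_2))$ embeds $\clh$ isometrically as a quotient module of $H^2(\D^4)$. So, by Theorem \ref{thm: bidisc}, both $L^2_a(\D^2)$ and $H^2(\D^4)$ have infinite dimensional Jordan blocks with no nontrivial joint hyperinvariant subspace. An affirmative answer to Question \ref{quest} for these two spaces could therefore not come only from kernels or closures of ranges of operators in the commutant. Indeed, the commutant of a cyclic tuple of this kind is commutative, so all such subspaces are hyperinvariant. For our example this is immediate from Section \ref{sec: limit} as far as functions of $X$, $W$ and $A$ are concerned: they commute with $A$, so each is either zero or injective with dense range.

\subsection{The remaining dimensions}
Each Bergman variable costs two Hardy variables, and $A$ costs one more. Both Bergman weights are used in Lemma \ref{lem: local}, where $z^N$ and $w^N$ must have small norm. The additional variable is used because the polynomials in $\clp_n$ are controlled only on the thin domains $\Omega_n$. Our method does not decide Question \ref{quest} for $L^2_a(\D^2)$, or for $H^2(\D^n)$ with $2\leq n\leq4$.

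\begin{thebibliography}{99}

\bibitem{Atz} A. Atzmon, \emph{Maximal, minimal, and primary invariant subspaces}, J. Funct. Anal. 185 (2001), 155--213.

\bibitem{Bad} C. Badea, \emph{Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces}, arXiv:2612.11974.

\bibitem{Cl} Claude (Anthropic), \emph{A counterexample to the invariant subspace problem on $\ell^2$}, preprint, Hexagon 2612.00240, 2026.

\bibitem{Gam} T. W. Gamelin, \emph{Uniform algebras and Jensen measures}, London Math. Soc. Lecture Note Ser. 32, Cambridge University Press, 1978.

\bibitem{GHH} K. Guo, W. He and S. Hou, \emph{Maximal invariant subspaces for a class of operators}, Ark. Mat. 48 (2010), 323--333.

\bibitem{Hed} H. Hedenmalm, \emph{Maximal invariant subspaces in the Bergman space}, Ark. Mat. 36 (1998), 97--101.

\bibitem{MoT} T. S. Motzkin and O. Taussky, \emph{Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. 80 (1955), 387--401.

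\bibitem{MT} V. M\"uller and Y. Tomilov, \emph{On the AI's solution to the hyperinvariant subspace problem}, arXiv:2612.00340.

\bibitem{MV} V. M\"uller and F.-H. Vasilescu, \emph{Standard models for some commuting multioperators}, Proc. Amer. Math. Soc. 117 (1993), 979--989.

\bibitem{OAI} OpenAI, \emph{Backward intertwiners and a transitive commutant}, preprint, 2026.

\bibitem{Ros} M. Rosenblum, \emph{Vectorial Toeplitz operators and the Fej\'er--Riesz theorem}, J. Math. Anal. Appl. 23 (1968), 139--147.

\bibitem{Tao} T. Tao, \emph{A motivated explanation of the negative solution to the invariant subspace problem}, arXiv:2612.21477.

\bibitem{Tre} T. T. Trent, \emph{Maximal invariant subspaces for $A^2_\alpha(D)$}, Proc. Amer. Math. Soc. 132 (2004), 2429--2432.

\bibitem{Yang} R. Yang, \emph{A brief survey on operator theory in $H^2(\D^2)$}, arXiv:1810.00133.

\end{thebibliography}

\end{document}
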